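\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\Bb}{\overline B}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Splash singularities for irrotational drops that start as a ball}
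\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a spherical drop of ideal fluid with zero vorticity can reach a splash singularity in finite time. The initial velocity potential is a harmonic polynomial of degree six. It can be taken arbitrarily close to the potential of Dirichlet's stretching spheroid, a solution that is smooth for all time. The surface stays real-analytic and collides with itself at exactly one point. The same holds for every ellipsoid of revolution, and in the plane we obtain a splash from every sufficiently eccentric ellipse.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the Problem}

The purpose of this paper is to show that a perfectly round drop in irrotational motion can collide with itself in finite time.

An ideal fluid fills a bounded region $\Omega(t)\subset\R^d$, $d=2$ or $3$, surrounded by vacuum. Its velocity $v$ and pressure $p$ satisfy
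\begin{gather}
v=\nabla\phi,\qquad \Delta\phi=0,\qquad \pa_tv+(v\cdot\nabla)v=-\nabla p-\mathbf g\quad\text{in }\Omega(t),\label{euler}\\
p=0\ \text{ on }\pa\Omega(t),\qquad \pa\Omega(t)\text{ moves with the fluid.}\label{bc}
\end{gather}
This is the compact version of the water wave problem, without surface tension. A freely falling frame removes the constant vector $\mathbf g$. We therefore set $\mathbf g=0$, and our results hold for any gravity. We normalize $\phi$ by Bernoulli's law $\phi_t+\frac12|\nabla\phi|^2+p=0$.

We recall some earlier work. Short-time well-posedness is due to Wu \cite{W1,W2} for water waves, and to Lindblad \cite{L} and Coutand--Shkoller \cite{CS1} for drops. It requires the Rayleigh--Taylor condition. For a non-rigid potential flow this condition follows from $-\Delta p=|\nabla v|^2$ and Hopf's lemma.

Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{C1} discovered that a smooth two-dimensional water wave can end in a \emph{splash}, in which the surface stays smooth but touches itself. Coutand and Shkoller \cite{CS2} proved this in three dimensions, with vorticity allowed. Splashes also occur with surface tension \cite{C2}, while a second fluid prevents them under natural regularity assumptions \cite{FIL}.

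In \cite{C1,CS2} one prescribes the splash and solves backward for a short time. The initial surface is thus already close to self-contact. The authors of \cite{C1} asked for a splash that develops from a simple initial shape, in their setting a graph, and proposed a computer-assisted approach; see also \cite[Conjecture 1.1]{C3}.

Here we prescribe the initial shape of a drop, and we keep the flow irrotational. The only freedom left is one scalar function on the initial surface. Moreover, on a round body the pressure acts on the same time scale as the deformation, so it cannot be treated as a small error.

The motion that we construct has three stages. First the ball is stretched into a needle. The circular cross-section of the needle is unstable, and we tune this instability so that the needle flattens into a \emph{ribbon}, of length about $t$, width about $1$ and thickness about $1/t$. On a ribbon the pressure is negligible and nothing stretches the width. An extra velocity of size $\ep$ therefore deforms the cross-section by a finite amount in time $1/\ep$. In the last stage this folds the ribbon until one of its faces meets itself.

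\subsection{Dirichlet's Ellipsoids}\label{secdir}

Let $B$ be the unit ball, with coordinates $\al$, and let $\cP_n$ be the polynomials of degree at most $n$. Dirichlet \cite{D} found the solutions $\Omega(t)=A(t)B$ with linear velocity. If $A=\diag(a_1,a_2,a_3)$ and $\det A=1$, the pressure is $\frac\mu2(1-|\al|^2)$, and the equations become
\begin{equation}\label{dir}
a_ia_i''=\mu:=\frac{\sum_l(a_l'/a_l)^2}{\sum_l a_l^{-2}},\qquad i=1,2,3 .
\end{equation}
These solutions exist for all time. See \cite{LH,LP,S} for their dynamics, and \cite{O,A} for linear stability studies of such flows and of stretching jets. In three dimensions we start the clock at $t=1$. We call a solution of \eqref{dir} a \emph{ribbon} if
\begin{equation}\label{ribbon}
tA'A^{-1}=\diag(1,0,-1)+O(1/t)\qquad(t\to\infty).
\end{equation}
Then $a_1\asymp t$, $a_3\asymp1/t$, and $a_2$ has a positive limit.

Write $\nabla_A=A^{-1}\nabla$, $\dv_A=\nabla_A\cdot{}$ and $\Delta_A=\dv_A\nabla_A$. We shall use a classical fact:
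\begin{equation}\label{fischer}
q\mapsto\Delta_A\big((1-|\al|^2)q\big)\ \text{ is a bijection of }\cP_n .
\end{equation}
Indeed, this map is injective by the maximum principle. For $\psi$ on $\pa B$, let $\Phi$ be the extension with $\Delta_A\Phi=0$, and set $\Lambda\psi=\al\cdot A^{-2}\nabla\Phi|_{\pa B}$. The operator $\Lambda$ is symmetric, and by \eqref{fischer} it does not raise degrees. Hence it preserves the spherical harmonics of each degree.

Now add $\ep\phi_1$ to the initial potential, where $\phi_1$ is a harmonic polynomial, and keep the initial domain. Suppose that the solutions are parametrized by maps $X(\cdot,t)$ on $\Bb$, smooth in $\ep$, with $X=A\al$ for $\ep=0$. Put $V=v\circ X$. Then $X_t=V+(\nabla X)\beta$, where $\beta$ is tangent to $\pa B$ and vanishes for $\ep=0$. A dot denotes $\pa_\ep$ at $\ep=0$. The function $\Phi(\al,t)=\dot\phi(A\al,t)$ satisfies $\Delta_A\Phi=0$, and
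\begin{equation}\label{Vdot}
\dot V=A^{-1}\nabla\Phi+A'A^{-1}\dot X,\qquad (A^{-1}\dot X)_t=A^{-2}\nabla\Phi+\dot\beta .
\end{equation}
On $\pa B$ let $\psi=\Phi$ and $m=\al\cdot A^{-1}\dot X$. Bernoulli's law gives $\Phi_t=-\dot p$, and \eqref{bc} gives $\dot p=\mu m$ on $\pa B$. Therefore
\begin{equation}\label{lin}
m_t=\Lambda\psi,\qquad \psi_t=-\mu m,\qquad m(1)=0,\qquad \psi(1)=\phi_1(A(1)\al).
\end{equation}
This is a finite system of ordinary differential equations, and we take it as the definition of $\Phi$. For a ribbon we shall see that the limits
\begin{equation}\label{omega}
\om_2=\lim_{t\to\infty}\frac{\pa_2^2\Phi}{a_2^2},\qquad
\om_3=\lim_{t\to\infty}\frac{\pa_2\pa_3\Phi}{2a_2a_3}
\end{equation}
exist. They measure the velocity with which the cross-section is eventually deformed.

\subsection{Main Results}

A solution \emph{ends in a splash} if it stays real-analytic up to a time at which its surface touches itself at exactly one point, with nonzero relative normal velocity. The precise statement is Definition \ref{defsplash}.

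\begin{theorem}\label{main}
Let $\Omega_0\subset\R^3$ be a ball, or any other ellipsoid of revolution about the $x_1$-axis, centered at the origin. Write $z=x_2+ix_3$. For every $\delta>0$ there are $c_2,c_3,c_6\in(-\delta,\delta)$ such that the solution of \eqref{euler}--\eqref{bc} with initial domain $\Omega_0$ and initial potential
\[
\phi_0=\tfrac12x_1^2-\tfrac14|z|^2+c_2\re z^2+c_3\im z^3+c_6\re z^6
\]
ends in a splash in finite time.
\end{theorem}

The plane has no ribbons, but the last stage of the motion is still possible there. It gives a splash from a strictly convex domain, with explicit data.

\begin{theorem}\label{plane}
Let $d=2$ and $z=x+iy$. For all small $\ep>0$, the solution with
\[
\Omega(0)=\{x^2+y^2/\ep^2<1\},\qquad \phi_0=\re\big(\tfrac43z^6-2z^4\big)+\tfrac16\im z^3
\]
ends in a splash. The splash time tends to $\frac12$ as $\ep\to0$.
\end{theorem}

These results follow from the next two theorems. The first provides a ribbon and a good perturbation of it. Put
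\begin{equation}\label{G0}
r^2=1-\al_1^2,\qquad G_0=32\al_2^4-32\al_2^2r^2+6r^4=32\big(\al_2^2-\tfrac12r^2\big)^2-2r^4 .
\end{equation}

\begin{theorem}[Ribbons]\label{thmribbon}
Let $\Omega_0$ be as in Theorem \ref{main}, with the volume of $B$, and let $\delta>0$. There is a ribbon with
\[
A(1)B=\Omega_0,\qquad A'A^{-1}(1)=\diag(1,-\tfrac12+\kappa,-\tfrac12-\kappa),\qquad|\kappa|<\delta,
\]
and there is a linear combination $\phi_1$ of $\im z^3$ and $\re z^6$, such that
\[
\om_2=\pa_2(\al_2G),\qquad \om_3=\al_2 .
\]
Here $G$ is a polynomial in $\al_1^2,\al_2^2$ with $\|G-G_0\|_{C^2(\Bb)}<\delta$.
\end{theorem}

The second theorem follows the nonlinear solution until the deformation is of order one. As in \cite{C1}, we allow the fluid to overlap itself and locate the first contact afterwards. We label the coordinates of the plane by $2,3$, and omit everything carrying the index $1$ when $d=2$. We write $F=(\nabla X)A^{-1}$, with columns $F_i$ and entries $F_{li}$.

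\begin{theorem}[Long-time existence]\label{thmlong}
In both statements below, the estimates hold in every $C^k(\Bb)$, uniformly in $t$, as $\ep\to0$.

\emph{(a)} Let $A$ be a ribbon and $\phi_1$ a harmonic polynomial. The limits \eqref{omega} exist. Assume that $(1+\tau\om_2,\tau\om_3)\ne0$ on $\Bb$ for $0\le\tau\le1$. Then for small $\ep>0$ the perturbed data have an immersed solution on $1\le t\le1/\ep$. There is a polynomial $\om_1$ such that, with $\om=(\om_1,\om_2,\om_3)$ and $\tau=\ep t$,
\begin{gather*}
F_1=e_1+o(1),\qquad F_2=e_2+\tau\om+o(1),\qquad F=I+O(\tau)+o(1),\\
\det F=1+o(1),\qquad \frac t{a_2}\pa_2V=\frac{ta_2'}{a_2}e_2+\tau\om+o(1).
\end{gather*}

\emph{(b)} Let $d=2$ and $A=\diag(1,\ep)$. Let $\phi_0$ be a harmonic polynomial and $\om=\pa_2\nabla\phi_0(\al_2,0)$. Assume that $e_2+t\om\neq0$ on $\Bb$ for $0\le t\le1$. Then for small $\ep$ the data $(AB,\phi_0)$ have an immersed solution on $0\le t\le1$, with
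\[
F=O(1),\qquad F_2=e_2+t\om+o(1),\qquad\det F=1+o(1),\qquad \pa_2V=\om+o(1).
\]

If the initial potential is even in $x_2$, then $X$ and $V$ commute with the reflection of the second coordinate.
\end{theorem}

The proof of Theorem \ref{thmlong} uses analytic norms built from the orthogonal polynomials on $B$. In these norms the pressure can be estimated uniformly as the drop becomes thin, including at its rim. The underlying algebra is known for the Leray projector in an ellipsoid, from Backus--Rieutord \cite{BR} and Colin de Verdi\`ere--Vidal \cite{CV}; we need the version with Dirichlet conditions. Variable coefficients are handled by conjugating with weights, as in Combes--Thomas \cite{CT}. The iteration is the abstract Cauchy--Kowalewski scheme of Nirenberg \cite{N1} and Nishida \cite{N2}, which is also used in \cite{C1}.

The difficulty in Theorem \ref{thmribbon} is that \eqref{lin} is oscillatory, so the limits \eqref{omega} might vanish by accident. We show that infinitely many ribbons issue from $\Omega_0$. On the needle, the azimuthal mode $k\ge2$ oscillates in $\log t$ with frequency $\sqrt{3k/4-1}$. The frequencies of the modes $3$ and $6$ are irrational multiples of that of the mode $2$, so the accident cannot happen for all of these ribbons.

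\subsection{Further Results}

We record two consequences and one limitation.
\begin{enumerate}
\item (Small data) Multiplying $\phi_0$ by a positive constant only rescales time. Hence a ball at rest is a limit, in any norm on $\cP_6$, of data that splash.
\item (Instability of Dirichlet's jet) For $c_2=c_3=c_6=0$ the solution is a spheroid for all time. Theorem \ref{main} shows that arbitrarily small analytic irrotational perturbations of this global solution break down.
\item (What is not proved) One would like an irrotational splash from every smooth initial domain. We do not obtain this. In particular, we do not treat the disc in the plane or the flat interface of the periodic problem. The proof needs an explicit solution that carries the fluid from the given shape to a thin one and leaves one direction unstretched.
\end{enumerate}

\section{Splash domains: transformation to the ball and back}\label{sec2}

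\begin{definition}\label{defsplash}
An \emph{immersed solution} is a pair of maps $X,V:\Bb\times I\to\R^d$, real-analytic in $\al$ and $C^1$ in $t$ with values in every $C^k(\Bb)$, with the following properties. Each $X(\cdot,t)$ is a local diffeomorphism, and the local velocity fields $V\circ X^{-1}$ satisfy \eqref{euler}--\eqref{bc} with a pressure $P=p\circ X$ defined on $\Bb$.

The solution \emph{ends in a splash} at time $T_*\in I$ if:
\begin{enumerate}
\item $X(\cdot,t)$ is injective on $\Bb$ for $t<T_*$;
\item at time $T_*$, exactly one pair of distinct points of $\Bb$ has the same image;
\item these two points lie on $\pa B$, the outer normals there are opposite, and the two sheets approach each other with nonzero normal velocity.
\end{enumerate}
\end{definition}

For $t<T_*$ this is an ordinary solution with $\Omega(t)=X(B,t)$. It is the unique smooth one, by the well-posedness theory cited above.

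We now write the equations on $B$. Put $M=\nabla X$, $J=\det M$ and $S=(\nabla V)M^{-1}$. For any field $\beta$ tangent to $\pa B$, consider
\begin{gather}
X_t=V+M\beta,\qquad V_t=W+(\nabla V)\beta,\qquad W=-M^{-T}\nabla P,\label{full}\\
-\dv\big(JM^{-1}M^{-T}\nabla P\big)=J\tr S^2\ \text{ in }B,\qquad P=0\ \text{ on }\pa B.\label{press}
\end{gather}
These equations imply $(\pa_t-\beta\cdot\nabla)S=-S^2-(\nabla^2p)\circ X$. Thus $\tr S$ and $S-S^T$ obey homogeneous linear equations along the flow of $\beta$. If they vanish initially, they vanish for all time, and $(X,V)$ is an immersed solution.

The Lagrangian choice $\beta=0$ is unsuitable, because material lines that cross a stretching sheet become strongly tilted. Let the indices $j,k$ run over the values other than $3$, and write
\[
Z_j=\pa_jX,\quad U_j=\pa_jV,\quad N=\pa_3X,\quad \nu_j=N\cdot Z_j,\quad \gamma_{jk}=Z_j\cdot Z_k .
\]
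Let $(\gamma^{jk})$ be the inverse of $(\gamma_{jk})$, and let $\langle f\rangle(\al)=\int_0^1f(\al_1,\al_2,\lambda\al_3)\,d\lambda$. We choose
\begin{equation}\label{beta}
b^k=-2\sum_j\gamma^{kj}N\cdot U_j,\qquad \beta^k=\al_3\langle b^k\rangle,\qquad \beta^3=-\sum_k\al_k\langle b^k\rangle .
\end{equation}
Then $\al\cdot\beta=0$ and $\pa_3\beta^k=b^k$. For Dirichlet's solutions, $\beta=0$.

We have $M_t=SM+M\nabla\beta+(\beta\cdot\nabla)M$. If $S$ is symmetric, it follows that
\[
\pa_t\nu_j=2N\cdot U_j+Z_j\cdot M\pa_3\beta+N\cdot M\pa_j\beta+\beta\cdot\nabla\nu_j .
\]
By \eqref{beta}, the first two terms add up to $\nu_j\pa_3\beta^3$. An immersed solution with this choice of $\beta$ therefore satisfies the \emph{reduced system}
\begin{equation}\label{red}
\begin{aligned}
\pa_tZ_j&=U_j+\pa_j(M\beta),&\qquad \pa_t\nu_j&=\nu_j\pa_3\beta^3+N\cdot M\pa_j\beta+\beta\cdot\nabla\nu_j,\\
\pa_tU_j&=\pa_j(W+SM\beta),& \pa_tJ&=\dv(J\beta).
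\end{aligned}
\end{equation}

We regard \eqref{red} as a closed system for $(Z_j,U_j,\nu_j,J)$, as follows. The vector $N$ is determined by $N\cdot Z_j=\nu_j$ and $\det M=J$. The matrix $S$ is the symmetric trace-free matrix for which
\[
SZ_j-U_j\in\operatorname{span}(Z_k),\qquad Z_k\cdot SZ_j=\tfrac12(Z_k\cdot U_j+Z_j\cdot U_k).
\]
Finally, $W$ and $\beta$ are given by \eqref{full}--\eqref{beta}. We will see that on a thin drop the system is a small perturbation of free motion, $\pa_tZ_j=U_j$ and $\pa_tU_j=0$.

We end this section by deducing the main results from Theorems \ref{thmribbon} and \ref{thmlong}.

\begin{proof}[Proof of Theorem \ref{main}]
By scaling, we may assume that $\Omega_0$ has the volume of $B$. On the closed unit disc, $G_0$ attains its minimum $-2$ exactly at $(\al_1,\al_2)=(0,\pm1/\sqrt2)$. These minima are nondegenerate, and $G_0\ge0$ where $\al_2=0$.

Apply Theorem \ref{thmribbon} with $\delta$ small. Then $G$ attains its minimum $G_*<-1$ at exactly two points $(0,\pm\al_*)$, with $0<\al_*<1$. Both are nondegenerate. Moreover $\om_2=G\ge-\frac14$ where $\al_2=0$. Since $\om_3=\al_2$, the hypothesis of Theorem \ref{thmlong}(a) holds.

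Let $(X,V)$ be the solution given by that theorem. For small $\ep$, its initial potential has the required form, with $c_2=\kappa/2$. The potential is even in $x_2$. Hence $X_2$ and $V_2$ are odd in $\al_2$, and the other components are even.

\emph{Step 1: $X(\cdot,t)$ is injective on $B_+=\Bb\cap\{\al_2\ge0\}$ for $1\le t\le1/\ep$.}
Suppose that $X(\al)=X(\al')$ with $\al\ne\al'$ in $B_+$. Then $\bar Fh=0$, where $h=A(\al-\al')$ and the bar denotes the average over the segment from $\al$ to $\al'$. We have $\bar F_1=e_1+o(1)$. Up to $o(1)$, the last two components of $\bar F_2$ are
\[
\big(1+\tau\bar\om_2,\ \tfrac12\tau(\al_2+\al_2')\big).
\]
This vector never vanishes for $\al,\al'\in B_+$ and $0\le\tau\le1$. By compactness, $\bar F_1$ and $\bar F_2$ are uniformly independent. Hence $|h_1|+|h_2|\le C|h_3|\le Ca_3$.

Put $\theta=\max_ja_3/a_j$. We have shown that $|\al_j-\al_j'|\le C\theta$. Also $\pa_3F_j=(a_3/a_j)\pa_jF_3=O(\theta)$. So $F_1$ and $F_2$ vary by $O(\theta)$ along the segment. The determinant is linear in the last column, and therefore
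\[
\det\bar F=1+O(\theta)+o(1).
\]
Since $\theta=O(t^{-2})$, this contradicts $\bar Fh=0$ for $t$ beyond a fixed time. Before that time $F=I+o(1)$, which is again a contradiction.

\emph{Step 2: the first contact.} Define
\[
\Gamma=\frac{X_2}{a_2\al_2}=\int_0^1F_{22}(\al_1,\lambda\al_2,\al_3,t)\,d\lambda=1+\tau G+o(1)\quad\text{in }C^2(\Bb).
\]
There is a first time $T_*$ at which $\min_{\Bb}\Gamma=0$, and $\ep T_*=-1/G_*+o(1)$. For $t<T_*$, the component $X_2$ has the sign of $\al_2$. By Step 1 and symmetry, $X$ is then injective on $\Bb$. In the same way, at $t=T_*$ the only points with equal images are the zeros of $\Gamma$ in $B_+$, paired with their mirror images.

These zeros lie within $o(1)$ of the segment $\{\al_1=0,\ \al_2=\al_*\}$. There, at time $T_*$,
\[
F_{22}=1+\tau G+\tau\al_2\pa_2G+o(1)=o(1),\qquad F_{32}=\tau\al_*+o(1).
\]
Since $F_1=e_1+o(1)$ and $\det F=1+o(1)$, we get $F_{32}F_{23}=-1+o(1)$. Thus
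\[
\pa_3\Gamma=\frac{a_3F_{23}}{a_2\al_2}<0 .
\]
As $\Gamma\ge0$, all the zeros lie on the upper hemisphere. Use $(\al_1,\al_2)$ as coordinates on it. Near $(0,\al_*)$ the function $\Gamma$ is strictly convex in these coordinates, so it has exactly one zero $\al^\circ$ in $B_+$.

Finally, $X_2\ge0$ on $B_+$, with equality at $\al^\circ$. So the outer normal at $\al^\circ$ is $-e_2$. Integrating the formula for $\pa_2V$ from $\al_2=0$ gives
\[
V_2(\al^\circ,T_*)=\frac{a_2\al_*}{T_*}\big(-1+o(1)\big)<0 .
\]
The mirror image has the opposite normal and the opposite value of $V_2$. This proves all the conditions in Definition \ref{defsplash}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Here $\om=(\pa_2(\al_2G),\al_2)$ with $G=8(\al_2^4-\al_2^2)$. This function vanishes at $0$ and has nondegenerate minima $G_*=-2$ at $\pm1/\sqrt2$. So Theorem \ref{thmlong}(b) applies. Repeat the preceding proof without the index $1$, with $\tau=t$ and $\theta=\ep$. It gives a splash at $T_*=\frac12+o(1)$, with $V_2(\al^\circ,T_*)=\al_*G_*+o(1)<0$.
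\end{proof}

\section{Proof of real-analytic long-time existence on the ball}

This section proves Theorem \ref{thmlong}.

\subsection{The function spaces}

Let $\Pi_n$ be the orthogonal projection of $L^2(B)$ onto $\cP_n\ominus\cP_{n-1}$, and let $\|\cdot\|$ be the $L^2$ norm. Fix $\si_0\in(0,1]$. For $\si\ge\si_0$, let $H_\si$ be the space of complex functions with finite norm
\[
\|f\|_\si^2=\sum_{n\ge0}w_\si(n)^2\|\Pi_nf\|^2,\qquad w_\si(n)=(1+\si_0n)^6e^{\si(n+1)} .
\]
We use the same notation for vectors and matrices.

\begin{lemma}\label{spaces}
Let $\si_0\le\si'<\si$. The constants in \emph{(a)} and \emph{(b)} depend only on $\si_0$.
\begin{itemize}
\item[\emph{(a)}] If $K$ is bounded on $L^2$ and $K\cP_n\subset\cP_{n+1}$ for all $n$, then
\[
\|Kf\|_\si\le Ce^\si\|K\|\,\|f\|_\si,\qquad \|\nabla Kf\|_{\si'}\le\frac{C\|K\|}{\si-\si'}\|f\|_\si .
\]
Also $\|f\|_{\si'}\le\|f\|_\si/(\si-\si')$.
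\item[\emph{(b)}] We have $\|fg\|_\si\le C\|f\|_\si\|g\|_\si$. This also holds for $\si=\si_0$.
\item[\emph{(c)}] Let $q$ be a matrix of rational functions whose denominators do not vanish on $\Bb$. As $\si_0\to0$, the norm of multiplication by $q$ on $H_\si$ is at most $\sup_B|q|+o(1)$. This is uniform for $\si\in[\si_0,2\si_0]$, and for numerators and denominators in compact sets of polynomials of bounded degree.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f=\Pi_nf$. The polynomial $\al\cdot\nabla f-nf$ has lower degree, so
\[
\int_{\pa B}|f|^2=\int_B\dv(\al|f|^2)=(2n+d)\|f\|^2 .
\]
If $g=\Pi_lg$ with $l<n$, then $\int_Bg\,\pa_if=\int_{\pa B}fg\,\al_i$. Thus $\|\Pi_l\pa_i\Pi_n\|\le2n+d$ for $l<n$, and this block vanishes for $l\ge n$. It follows that
\begin{equation}\label{markov}
\|\Pi_l\pa_if\|\le(2n+2+d)(n+1-l)^{1/2}\|f\|\qquad(f\in\cP_{n+1},\ l\le n).
\end{equation}

The blocks $\Pi_lK\Pi_n$ vanish for $l>n+1$, and the blocks $\Pi_l\pa_iK\Pi_n$ vanish for $l>n$. In the remaining ranges we have, respectively,
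\[
\frac{w_\si(l)}{w_\si(n)}\le2^6e^\si e^{-\si_0(n+1-l)},\qquad
\frac{w_{\si'}(l)}{w_\si(n)}\le e^{-(\si-\si')(n+1)}e^{-\si_0(n-l)} .
\]
Now (a) follows from \eqref{markov} and Young's inequality for convolutions.

By \eqref{markov}, $\|\nabla f\|\le C(1+n)^2\|f\|$ on $\cP_n$. Sobolev's inequality then gives $\|f\|_\infty\le C(1+n)^4\|f\|$ on $\cP_n$. Multiplication by an element of $\cP_l$ shifts the index $n$ by at most $l$, and $w_\si(n+l)\le2^6e^{\si l}w_\si(n)$ for $l\le n$. Therefore
\[
\Big\|\Pi_lg\sum_{n\ge l}\Pi_nf\Big\|_\si\le C(1+l)^5e^{\si l}\|\Pi_lg\|\,\|f\|_\si .
\]
Sum over $l$ by Cauchy--Schwarz, and exchange the roles of $f$ and $g$ for the remaining terms. This proves (b).

For (c), let $\mathsf w=\sum_nw_\si(n)\Pi_n$, an isometry from $H_\si$ onto $L^2$. We have $|\log w_\si(n)-\log w_\si(n')|\le8\si_0|n-n'|$. Hence, for $q\in\cP_l$,
\[
\|\mathsf wq\mathsf w^{-1}-q\|_{L^2\to L^2}\le(2l+1)(e^{8\si_0l}-1)\|q\|_\infty\longrightarrow0 .
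\]
Convergence in operator norm is preserved by products, and by inverses when the limit is invertible. This proves (c).
\end{proof}

Iterating (a) with $K=I$ shows that, for $\si>\si_0$, the elements of $H_\si$ are real-analytic on $\Bb$ and $\|\cdot\|_\si$ controls every $C^k$ norm.

\subsection{Estimates for the pressure and for the reduced system}

Let $A(t)$ be a positive diagonal matrix with constant determinant, and let $T(t)>0$ be a time scale. We normalize the unknowns by
\[
Y=(F_j,E_j,\hat\nu_j,\hat J)=\Big(\frac{Z_j}{a_j},\ \frac{TU_j}{a_j},\ \frac{\nu_j}{a_ja_3},\ \frac J{\det A}\Big),\qquad \theta=\max_j\frac{a_3}{a_j}.
\]
We call $Y$ a \emph{state}. The system \eqref{red} becomes
\begin{equation}\label{norm}
Y'=\cL(t)Y+\frac\theta T\,\cN(t,Y),
\end{equation}
where
\[
\cL Y=\Big(\frac{E_j}T-\frac{a_j'}{a_j}F_j,\ \Big(\frac{T'}T-\frac{a_j'}{a_j}\Big)E_j,\ -\Big(\frac{a_j'}{a_j}+\frac{a_3'}{a_3}\Big)\hat\nu_j,\ 0\Big).
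\]
The four components of $(\theta/T)\cN$ are
\begin{equation}\label{terms}
\frac{\pa_j(FA\beta)}{a_j},\qquad \frac{T\pa_j(W+SFA\beta)}{a_j},\qquad
\hat\nu_j\pa_3\beta^3+\frac{F_3\cdot F\pa_j(A\beta)}{a_j}+\beta\cdot\nabla\hat\nu_j,\qquad\dv(\hat J\beta).
\end{equation}

A set $\cK$ of states is \emph{admissible} if it is a compact set of real polynomials of bounded degree, all of which satisfy $\det(F_j\cdot F_k)>0$ and $\hat J>0$ on $\Bb$.

\begin{proposition}\label{propN}
Let $\cK$ be admissible, and let $\theta$ range in a bounded set.
\begin{itemize}
\item[\emph{(a)}] There are $\si_0,\rho,C>0$, independent of $A$ and $T$, with the following property. For $\si_0\le\si'<\si\le2\si_0$, the map $\cN$ is holomorphic from the $\rho$-neighborhood of $\cK$ in $H_\si$ into $H_{\si'}$. There, $\cN$, $D\cN$ and $D^2\cN$ are bounded by $C/(\si-\si')$.
\item[\emph{(b)}] If the states in $\cK$ are constant in $\al$, this holds for any $\si_0\in(0,1]$, with $2\si_0$ replaced by any $\si_+$. Now $\rho$ and $C$ depend on $\si_0$ and $\si_+$.
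\item[\emph{(c)}] Let $A$ solve \eqref{dir}, and let $Y^0(t)$ be the state of the solution $X=A\al$. Then $D\cN(t,Y^0)$ preserves each $\cP_n$. On a bounded time interval, its norm from $H_\si$ to $H_{\si'}$ is at most $C_1/(\si-\si')$ for all $\si_0\le\si'<\si<\infty$, with $C_1$ independent of $\si,\si'$.
\end{itemize}
\end{proposition}

\begin{proof}
The quantities $F$, $F^{-1}$, $TS$, $\hat b^k=T(a_k/a_3)b^k$ and $\Xi=\hat JF^{-1}F^{-T}$ are rational functions of $Y$ that do not involve $A$ or $T$. Their denominators are products of powers of $\det(F_j\cdot F_k)$ and $\hat J$. Take $\si_0$ small. By Lemma \ref{spaces}(c), the reciprocals of these denominators are bounded in $H_\si$ on $\cK$. By Lemma \ref{spaces}(b), all five quantities are then bounded and holomorphic in a neighborhood of $\cK$.

On $\cK$ the matrix $\Xi$ is uniformly positive definite. So there are $\lambda,c>0$ with $|I-\lambda\Xi|\le1-3c$ pointwise. Decreasing first $\si_0$ and then $\rho$, we obtain on the $\rho$-neighborhood
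\begin{equation}\label{contr}
\|(I-\lambda\Xi)f\|_\si\le(1-c)\|f\|_\si .
\end{equation}

Let $Q$ be the orthogonal projection of $L^2(B)^d$ onto $\{\nabla_AP:P\in H^1_0(B)\}$. By \eqref{fischer}, $Q$ preserves the vector fields of degree at most $n$. Being self-adjoint, it commutes with every $\Pi_n$. Thus $Q$ has norm one on $H_\si$, whatever $A$ is.

Let $K_Af=\nabla_AP_0$, where $-\Delta_AP_0=f$ and $P_0\in H^1_0$. Poincar\'e's inequality in the direction $\al_3$ gives $\|P_0\|\le2a_3\|\nabla_AP_0\|$, so $\|K_A\|\le2a_3$ on $L^2$. By \eqref{fischer}, $K_A\cP_n\subset\cP_{n+1}$. Hence $K_A$ has norm at most $Ca_3$ on $H_\si$.

For $\xi=\nabla_AP$, equation \eqref{press} reads $-\dv_A(\Xi\xi)=\hat J\tr S^2$. This is equivalent to
\begin{equation}\label{neumann}
\xi=\lambda K_A(\hat J\tr S^2)+Q(I-\lambda\Xi)\xi .
\end{equation}
By \eqref{contr}, a Neumann series solves \eqref{neumann}, holomorphically in $Y$. Since $W=-F^{-T}\xi$, we obtain
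\[
\|W\|_\si\le Ca_3T^{-2}.
\]

The average $\langle\cdot\rangle$ is bounded on $L^2(B)$ by Hardy's inequality, and it does not raise degrees. So \eqref{beta} and Lemma \ref{spaces}(a) give
\[
\|\beta\|_\si\le C\theta/T,\qquad\|A\beta\|_\si\le Ca_3/T .
\]
Each term of \eqref{terms} contains exactly one derivative. Therefore $\|\cN\|_{\si'}\le C/(\si-\si')$. Cauchy's estimates, with $\rho$ halved, bound $D\cN$ and $D^2\cN$. This proves (a). Multiplication by a constant matrix commutes with the $\Pi_n$, so Lemma \ref{spaces}(c) is not needed for constant states. This gives (b).

At $Y^0$ we have $F=\Xi=I$, $\hat\nu_j=0$ and $\beta=0$, and $\xi=-\mu A^{-1}\al$ has degree one. The variation of $\xi$ is
\[
\delta\xi=K_A\,\delta(\hat J\tr S^2)-Q(\delta\Xi\,\xi).
\]
Thus $\delta W$ and $\delta\beta$ are obtained from $\delta Y$ by $L^2$-bounded operators that raise degrees by at most one. By \eqref{terms}, $D\cN(t,Y^0)=\sum_i\pa_iK_i$ with operators $K_i$ of this kind. Now (c) follows from Lemma \ref{spaces}(a).
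\end{proof}

The operators $Q$ and $K_A$ depend continuously on $A$ on each $\cP_n$, and they are locally uniformly bounded. Hence $\cN$ is jointly continuous in $(t,Y)$.

\subsection{An abstract Cauchy--Kowalewski lemma}

We need Nishida's theorem \cite{N2} in an integral form, so we include the proof.

\begin{lemma}\label{CK}
Let $I=[t_0,t_1]$ and $\si_0\le\si_-<\si_+$. Let $\Psi(t,s)$ be continuous matrices, independent of $\al$, with $|\Psi(t,s)|\le C_0$ for $s\le t$. For $\si_-\le\si'<\si\le\si_+$, suppose that $\cG:I\times\{\|y\|_\si<\rho\}\to H_{\si'}$ is continuous, that $\cG(t,0)=0$, and that
\[
\|\cG(t,y)-\cG(t,\tilde y)\|_{\si'}\le\frac{\ell(t)}{\si-\si'}\|y-\tilde y\|_\si,\qquad 32C_0\int_I\ell<\si_+-\si_- .
\]
Let $f\in C(I;H_{\si_+})$, and suppose that $\|f\|_*:=\sup_I\|f\|_{\si_+}<\rho/8$. Then
\[
y(t)=f(t)+\int_{t_0}^t\Psi(t,s)\cG(s,y(s))\,ds
\]
has a solution with $\sup_I\|y\|_{\si_-}\le8\|f\|_*$. Two solutions that stay in the ball $\|y\|_{\si_+}<\rho$ coincide.
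\end{lemma}

\begin{proof}
Let $y_i$ be the Picard iterates, starting from $y_0=0$. Put $\Delta=\si_+-\si_-$ and
\[
\delta_i(\si,t)=\si_+-\tfrac12(1-2^{-i})\Delta-\si-16C_0\int_{t_0}^t\ell,\qquad
m_i=\sup_{\si\ge\si_-,\ \delta_i>0}\delta_i\|y_{i+1}(t)-y_i(t)\|_\si .
\]
Then $m_0\le\Delta\|f\|_*$. Assume that $m_l\le4^{-l}m_0$ for $l\le i$. Where $\delta_{i+1}>0$ we have $\delta_l>2^{-l-2}\Delta$ for $l\le i$. So $y_i$ and $y_{i+1}$ have norm at most $8\|f\|_*$ there.

At time $s$, apply the Lipschitz bound between $\si$ and $\si+\frac12\delta_{i+1}(\si,s)$. This gives
\[
\|y_{i+2}(t)-y_{i+1}(t)\|_\si\le\int_{t_0}^t\frac{4C_0\ell(s)m_i}{\delta_{i+1}(\si,s)^2}\,ds\le\frac{m_i}{4\delta_{i+1}(\si,t)} .
\]
Thus $m_{i+1}\le m_i/4$. The iterates converge uniformly on $I$ in some $H_\si$ with $\si>\si_-$, and the limit solves the equation. The same estimate for a difference of two solutions gives uniqueness.
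\end{proof}

Call a state \emph{potential} if it comes from maps $(X,V)$ for which $(\nabla V)M^{-1}$ is symmetric and trace-free. Equivalently, the matrices $M$ and $SM$ built from $Y$ are gradients, and $SZ_j=U_j$. This is a closed condition.

\begin{lemma}\label{consist}
Let $Y$ be a real solution of \eqref{norm}, continuous in $H_\si$ for some $\si>\si_0$, that stays in a neighborhood as in Proposition \ref{propN}. If $Y$ is initially potential, then it is the state of an immersed solution.
\end{lemma}

\begin{proof}
Suppose that $Y$ is potential at a time $t'$. Differentiating \eqref{full} gives a system for the full matrices $M$ and $U=\nabla V$:
\[
M_t=U+\nabla(M\beta),\qquad U_t=\nabla(W+U\beta),\qquad S=UM^{-1}.
\]
Near the state at time $t'$, its right side is holomorphic and bounded by $C/(\si-\si')$. Indeed, the proof of Proposition \ref{propN} used only \eqref{contr} and the invertibility of $F$ and $(F_j\cdot F_k)$, and these are open conditions.

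Lemma \ref{CK} therefore solves this system for a short time after $t'$, with a slightly smaller $\si$. The matrices $M$ and $U$ remain gradients. By Section \ref{sec2} we obtain an immersed solution, and its state satisfies \eqref{norm}. By uniqueness, this state equals $Y$. Since being potential is a closed condition, $Y$ is potential at all times. We recover $X$ and $V$ by integrating \eqref{full}.
\end{proof}

\subsection{Proof of long-time existence (Theorem \ref{thmlong})}

We begin with (a). Take $A$ to be the ribbon and $T=t$. The state of the ribbon is
\[
Y^0(t)=\Big(e_j,\ \frac{ta_j'}{a_j}e_j,\ 0,\ 1\Big)=Y^\infty+O(1/t).
\]
The initial state is $Y^0(1)+\ep\dot Y(1)$, with $\dot Y(1)$ a polynomial. Let $\dot Y(t)$ solve the linearization of \eqref{norm} at $Y^0$. By Proposition \ref{propN}(c), it stays in a fixed $\cP_n$. Put $Y^{\rm app}=Y^0+\ep\dot Y$.

\emph{Step 1: bounded time intervals.} We claim that, for any $\si_0$, $\si_->\si_0$ and $t_1$, and for small $\ep$, the solution exists on $[1,t_1]$ and
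\begin{equation}\label{step1}
\|Y-Y^{\rm app}\|_{\si_-}\le C\ep^2 .
\end{equation}
Write the integral equation for $y=Y-Y^{\rm app}$, with $\Psi=I$. Let $\cG(t,y)$ be the difference between the right sides of \eqref{norm} at $Y^{\rm app}+y$ and at $Y^{\rm app}$. The term $f$ is the integral of the residual of $Y^{\rm app}$, so it is $O(\ep^2)$ in every $H_{\si_+}$.

By Proposition \ref{propN}(b),(c), on a ball of small radius $\rho$ we may take
\[
\ell=C_2+C(\si_+)(\rho+|\ep|),
\]
where $C_2$ does not depend on $\si_+$. Choose $\si_+=\si_-+32(C_2+1)t_1$, and then $\rho$ and $\ep$ small. Lemma \ref{CK} gives \eqref{step1}.

The iteration converges for complex $\ep$ as well, so the solution is holomorphic in $\ep$. By Lemma \ref{consist}, $\dot Y$ is the variation of a family of true solutions. Thus \eqref{Vdot} and \eqref{lin} apply at all times.

\emph{Step 2: the linearized solution at infinity.} By \eqref{ribbon}, $\theta/T=O(t^{-2})$ and $\cL=L/t+O(t^{-2})$. The constant matrix $L$ acts by
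\[
(F_1,E_1)\mapsto(E_1-F_1,0),\qquad(F_2,E_2)\mapsto(E_2,E_2),\qquad(\hat\nu_1,\hat\nu_2,\hat J)\mapsto(0,\hat\nu_2,0).
\]
Absorbing the error in the nonlinearity, we write
\begin{equation}\label{late}
Y'=t^{-1}LY+t^{-2}\widetilde\cN(t,Y),
\end{equation}
where $\widetilde\cN$ satisfies Proposition \ref{propN}(a),(b).

The matrix $L$ is diagonalizable, with eigenvalues $-1,0,1$. Hence $\Psi(t,s)=(s/t)(t/s)^L$ is bounded for $s\le t$. As $t\to\infty$, it tends to the spectral projection for the eigenvalue $1$.

On $\cP_n$ we have $\dot Y'=(L/t+O(t^{-2}))\dot Y$. By Duhamel's formula and Gronwall's inequality, $\dot Y/t$ converges to some $Y^1\in\ker(L-1)$. In $Y^1$, the components $F_2$ and $E_2$ are equal to one polynomial vector $\om$, and all the other components except $\hat\nu_2$ vanish. Differentiating the first identity of \eqref{Vdot} in $\al_2$ gives
\[
\frac{\dot E_2}t=\frac1{a_2}A^{-1}\nabla\pa_2\Phi+tA'A^{-1}\,\frac{\dot F_2}t .
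\]
Let $t\to\infty$ and use \eqref{ribbon}. The last two components show that the limits \eqref{omega} exist and are the last two components of $\om$.

\emph{Step 3: times up to $1/\ep$.} By hypothesis, the set $\cK=\{Y^\infty+\tau Y^1:0\le\tau\le1\}$ is admissible. Take $\si_0$, $\rho$ and $C$ from Proposition \ref{propN}(a), and set $\si_-=\frac54\si_0$, $\si_+=\frac74\si_0$. These choices do not depend on $t_1$, which we now take large.

We have $\sup_{t\le1/\ep}\ep\|\dot Y-tY^1\|_{2\si_0}\to0$. So, for small $\ep$ and $t_1\le t\le1/\ep$, the segment from $Y^0$ to $Y^{\rm app}$ lies within $\rho/4$ of $\cK$.

Write $Y=Y^{\rm app}+ty$. Then \eqref{late} takes the form of Lemma \ref{CK} on $[t_1,1/\ep]$, with the kernel $\Psi$ of Step 2 and
\begin{align*}
\cG(s,y)&=s^{-3}\big[\widetilde\cN(s,Y^{\rm app}+sy)-\widetilde\cN(s,Y^{\rm app})\big],\\
f(t)&=\Psi(t,t_1)y(t_1)+\int_{t_1}^t\Psi(t,s)s^{-3}\big[\widetilde\cN(s,Y^{\rm app})-\widetilde\cN(s,Y^0)-\ep D\widetilde\cN(s,Y^0)\dot Y\big]ds .
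\end{align*}
On the ball $\|y\|_\si<\rho\ep/4$ we may take $\ell(s)=Cs^{-2}$. We fix $t_1$ so large that the condition on $\int\ell$ holds.

Step 1, applied with this $t_1$, gives $\|y(t_1)\|_{2\si_0}=O(\ep^2)$. The last bracket is $O(\ep^2s^2)$ in $H_{\si_+}$, by the bound on $D^2\widetilde\cN$. Thus $\|f\|_*\le C\ep^2\log(1/\ep)$, which is less than $\rho\ep/32$ for small $\ep$. Lemma \ref{CK} gives a solution up to $t=1/\ep$, with
\[
\|Y-Y^{\rm app}\|_{\si_-}\le C\ep^2t\log(1/\ep)\le C\ep\log(1/\ep).
\]
Hence $Y=Y^0+\ep tY^1+o(1)$ uniformly on $[1,1/\ep]$. By Lemma \ref{consist}, $Y$ is the state of an immersed solution. Since $F$ is a Lipschitz function of $Y$, all the estimates in (a) follow.

For (b), take $A=\diag(1,\ep)$ and $T=1$. Then $\theta=\ep$ and $\cL Y=(E_2,0,0,0)$. The curve $Y^{\rm app}(t)=(e_2+t\om,\om,0,1)$ solves $Y'=\cL Y$, its range is admissible, and $Y(0)=Y^{\rm app}(0)+O(\ep)$. Apply Lemma \ref{CK} to $y=Y-Y^{\rm app}$, with $\Psi(t,s)=e^{(t-s)\cL}$, $\ell=C\ep$ and $f=O(\ep)$. We get $Y=Y^{\rm app}+O(\ep)$ on $[0,1]$, and Lemma \ref{consist} completes the proof.

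Finally, \eqref{full}--\eqref{beta} are invariant under the reflection of the second coordinate. The symmetry statement follows from uniqueness.\qed

\section{Proof of the existence of ribbons}

This section proves Theorem \ref{thmribbon}. Put
\[
a_1=e^s,\qquad a_2=e^{u-s/2},\qquad a_3=e^{-u-s/2},\qquad \eta=\mu/(a_1')^2 .
\]
We use $s$ as the time variable, starting at the value $s_0$ determined by $\Omega_0$. For $a_1'>0$, the system \eqref{dir} is equivalent to $(\log a_1')_s=\eta$ together with
\begin{equation}\label{ueq}
u_{ss}-2u_s+\big(\tfrac34+u_s^2\big)\tanh2u=-\eta\big(u_s-\tfrac12\tanh2u\big),\qquad
\eta=\frac{\frac32+2u_s^2}{1+2e^{3s}\cosh2u}.
\end{equation}
Indeed, the first equation is $a_2a_2''=a_3a_3''$, and the second is the formula for $\mu$. The needle is the solution $u\equiv0$.

\subsection{A matching lemma}

\begin{lemma}\label{match}
Let $\mathsf B$ be a real $2\times2$ matrix with eigenvalues $\pm i\lambda$, $\lambda>0$. For large $R$, let $\Theta^R$ be real matrices on $[s_0,R]$ with $|\Theta^R(s)|\le C(e^{-s}+e^{s-R})$. Suppose that $\Theta^R(s)$ and $\Theta^R(R+s)$ converge pointwise as $R\to\infty$. Then the propagator $\Psi^R$ of $y_s=(\mathsf B+\Theta^R)y$ is uniformly bounded on $[s_0,R]^2$.

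Moreover, if real vectors $x^R,y^R$ have nonzero limits, then
\[
x^R\cdot\Psi^R(R,s_0)y^R=c\cos(\lambda R+b)+o(1)
\]
for some constants $c\ne0$ and $b$. The same holds with $\Psi^R(s_0,R)$ in place of $\Psi^R(R,s_0)$.
\end{lemma}

\begin{proof}
The group $e^{s\mathsf B}$ is bounded, so the first claim follows from Gronwall's inequality. Split the interval at $s_1$ and $R-s_1$. The propagator across the middle part is $e^{(R-2s_1)\mathsf B}+O(e^{-s_1})$. Those across the two ends converge as $R\to\infty$. Letting $s_1\to\infty$ afterwards gives
\[
\Psi^R(R,s_0)=\Psi_+e^{R\mathsf B}\Psi_-+o(1),
\]
with constant invertible matrices $\Psi_\pm$. A nonzero orbit of $e^{R\mathsf B}$ is an ellipse, so no nonzero linear functional vanishes on it. The formula follows, and so does its analogue for the inverse.
\end{proof}

We write $\lambda_k=\sqrt{3k/4-1}$ for $k\ge2$.

\subsection{Infinitely many ribbons}

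In the variables $q=e^{-2u}$, $\zeta=e^{-3s}$ and $u_s$, equation \eqref{ueq} is a smooth autonomous system near $(0,0,\frac12)$. This point is an equilibrium with eigenvalues $-1,-3,1$. Its stable manifold is a graph $u_s=\frac12+f(q,\zeta)$. We have $f(0,\zeta)=0$, because the line $q=0$, $u_s=\frac12$ is invariant.

Fix a small $q_0>0$. For large $R$, let $u^R$ be the solution on this manifold with $q=q_0$ at $s=R$. Then, uniformly in $R$,
\begin{equation}\label{after}
e^{-2u^R}\asymp e^{R-s},\qquad u^R_s=\tfrac12+O(e^{R-s})\qquad(s\ge R).
\end{equation}

As $R\to\infty$, the functions $u^R(R+\cdot)$ converge locally in $C^1$ to a solution $u^\infty$ of \eqref{ueq} with $\eta=0$. That equation implies
\[
\frac d{ds}\Big[\big(\tfrac34+u_s^2\big)\cosh2u\Big]=4u_s^2\cosh2u .
\]
So $u^\infty$ exists on all of $\R$. By LaSalle's principle, $(u^\infty,u^\infty_s)\to0$ as $s\to-\infty$.

While $(u,u_s)$ is bounded, the vector $y=e^{R-s}(u,u_s)$ satisfies
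\[
y_s=\begin{pmatrix}-1&1\\-\frac32&1\end{pmatrix}y+\Theta^Ry,\qquad|\Theta^R|\le C(e^{-3s}+u^2+u_s^2),
\]
where $\Theta^R$ is a continuous function of $(e^{-3s},u,u_s)$. The constant matrix has eigenvalues $\pm i\lambda_2$.

Choose $s_1$ so that $(u^\infty,u_s^\infty)(-s_1)$ is very small, and solve backward from $R-s_1$. As long as $|y|$ stays below a fixed multiple of $|y(R-s_1)|$, the quadratic terms contribute very little to $\int|\Theta^R|$. Gronwall's inequality closes this bootstrap. So, for large $R$, the solution $u^R$ exists down to $s_0$, and
\begin{equation}\label{before}
|u^R|+|u^R_s|\le Ce^{s-R}\qquad(s_0\le s\le R).
\end{equation}

Lemma \ref{match} now gives $e^Ru^R(s_0)=c\cos(\lambda_2R+b)+o(1)$ with $c\neq0$. The left side is continuous in $R$. Hence there are $R_i\to\infty$ with
\begin{equation}\label{Ri}
u^{R_i}(s_0)=0,\qquad R_{i+1}-R_i\to\pi/\lambda_2 .
\end{equation}

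For $R=R_i$, recover the time $t$ from $(\log a_1')_s=\eta$ and $a_1'(1)=a_1(1)$. Since $\eta=O(e^{-3s})$, we have $a_1'=c'+O(a_1^{-3})$ and $a_1=c't+O(1)$ for some $c'>0$. Together with \eqref{after}, this gives \eqref{ribbon}. We have found ribbons with $A(1)B=\Omega_0$ and $\kappa=u_s^{R_i}(s_0)\to0$.

\subsection{The linearized equation along the ribbons}

We study \eqref{lin} along $u^R$ for all large $R$. On $\pa B$ write $\al_2+i\al_3=re^{i\vartheta}$, so that the area element is $d\al_1\,d\vartheta$. The spherical harmonics of degree $n$ are spanned by $P_n^k(\al_1)\cos k\vartheta$ and $P_n^k(\al_1)\sin k\vartheta$. The operator $\Lambda$ commutes with the three coordinate reflections. Hence it preserves the following two spaces:
\begin{itemize}
\item the \emph{even class}, spanned by the cosine modes with $n=6$ and $k=0,2,4,6$;
\item the \emph{odd class}, spanned by the sine modes with $n=3$ and $k=1,3$.
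\end{itemize}
The top modes $k=n$ are multiples of $\re(\al_2+i\al_3)^6$ and $\im(\al_2+i\al_3)^3$. We take them as initial values of $\psi$, with $m=0$.

The quadratic form of $\Lambda$ is the minimum of $\int_B\sum_ia_i^{-2}|\pa_i\Phi|^2$ over all extensions $\Phi$ of $\psi$. Let $\Lambda^\flat$ be the operator obtained by dropping the term $i=1$. It solves a Dirichlet problem in an ellipse on each slice $\al_1=\text{const}$.

Let $\varpi=\tanh u=(a_2-a_3)/(a_2+a_3)$. The function $e^{ik\vartheta}+\varpi^ke^{-ik\vartheta}$ is a polynomial in $a_2\cos\vartheta+ia_3\sin\vartheta$. Its real and imaginary parts are therefore boundary values of conjugate harmonic functions. It follows that $\Lambda^\flat$ is diagonal, and that it vanishes for $k=0$. For $k\ge1$,
\[
a_1^{-1}\Lambda^\flat=k\,\frac{1-\varpi^k}{1+\varpi^k}\ \text{ on }\cos k\vartheta,\qquad
a_1^{-1}\Lambda^\flat=k\,\frac{1+\varpi^k}{1-\varpi^k}\ \text{ on }\sin k\vartheta .
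\]
The slicewise harmonic extension of $\psi$ is a polynomial of degree at most $n$, by the proof of \eqref{fischer}. It is bounded by $\sup|\psi|$. Using it as a competitor, we obtain on both classes
\begin{equation}\label{flat}
0\le\Lambda-\Lambda^\flat\le Ca_1^{-2},
\end{equation}
uniformly in $u$.

Put $\tilde m=ma_1'/a_1^2$ and $h=e^{3s}\eta$. Then \eqref{lin} becomes
\[
\psi_s=-h\tilde m,\qquad \tilde m_s=a_1^{-1}\Lambda\psi-(2-\eta)\tilde m,\qquad h=\frac{\frac32+2u_s^2}{e^{-3s}+2\cosh2u}.
\]
Take as unknown $y=(\psi,\tilde m)$ in the even class, and $y=(e^{2u}\psi,\tilde m)$ in the odd class. The components $y_k\in\R^2$ satisfy
\[
(y_k)_s=\mathsf B_k^R(s)y_k+(\mathsf E^R(s)y)_k .
\]
Here $\mathsf E^R$ comes from $\Lambda-\Lambda^\flat$, so $|\mathsf E^R|\le Ce^{-3s}$ by \eqref{flat}. By \eqref{before},
\[
\mathsf B_k^R=\begin{pmatrix}0&-\frac34\\k&-2\end{pmatrix}+O(e^{-3s}+e^{s-R})\qquad(s_0\le s\le R).
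\]
By \eqref{after}, for $s\ge R$,
\[
\mathsf B_k^R=\begin{pmatrix}0&0\\0&-2\end{pmatrix}+O(e^{R-s})\ \text{ (even class)},\qquad
\mathsf B_k^R=\begin{pmatrix}1&-2\\1&-2\end{pmatrix}+O(e^{R-s})\ \text{ (odd class)}.
\]
The first constant matrix has eigenvalues $0,-2$ for $k=0$, eigenvalues $-\frac12,-\frac32$ for $k=1$, and eigenvalues $-1\pm i\lambda_k$ for $k\ge2$. The other two have eigenvalues $0,-2$ and $0,-1$, and their kernels are spanned by $(1,0)$ and $(2,1)$.

Let $\Psi_k(s,s')$ be the propagator of $\mathsf B_k^R$. All the error terms are integrable, uniformly in $R$. We draw three conclusions.
\begin{itemize}
\item For $s\ge s'$, the matrix $\Psi_k(s,s')$ is uniformly bounded, and it has a limit as $s\to\infty$. By Gronwall's inequality, the same is true of $y$.
\item For $k\ge2$, we have $|\Psi_k(\infty,s')|\le Ce^{s'-R}$.
\item As $R\to\infty$, the matrix $\Psi_k(\infty,R)$ converges to the corresponding matrix for $u^\infty$. The first row of the limit is nonzero, because the limiting system has a solution that tends to the kernel vector above.
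\end{itemize}

For $k\ge2$, Duhamel's formula gives
\[
e^Ry_k(\infty)=e^R\Psi_k(\infty,s_0)y_k(s_0)+\int_{s_0}^\infty e^R\Psi_k(\infty,s)(\mathsf E^Ry)_k\,ds .
\]
The integrand is bounded by $Ce^{-2s}$. We claim that it tends to zero for each fixed $s$ as $R\to\infty$. Indeed, $u^R\to0$ locally in $C^1$. When $u\equiv0$, the polynomial $(\al_2+i\al_3)^n$ is its own extension for both $\Lambda$ and $\Lambda^\flat$. So the limiting solution stays in the top mode, where $\mathsf Ey=0$.

By dominated convergence, the integral is $o(1)$. Hence $e^Ry_k(\infty)\to0$ for $2\le k<n$. For $k=n$, apply Lemma \ref{match} to the equation of $e^s\Psi_n(s,s_0)$. The first component of $e^Ry_n(\infty)$ equals
\begin{equation}\label{phase}
C_n\cos(\lambda_nR+b_n)+o(1),\qquad C_n\ne0,\qquad n=3,6 .
\end{equation}

\subsection{Proof of Theorem \ref{thmribbon}}

The ratios $\lambda_3/\lambda_2=\sqrt{5/2}$ and $\lambda_6/\lambda_2=\sqrt7$ are irrational. By \eqref{Ri}, there is $c>0$ such that, among any three consecutive large indices $i$, each of the two cosines in \eqref{phase} has modulus less than $c$ for at most one $R_i$. So both have modulus at least $c$ along a subsequence. We restrict to this subsequence. For each of its ribbons we compute the limits \eqref{omega}.

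In the even class, $\psi$ converges as $t\to\infty$. After multiplication by a constant, its limit is
\[
\re(\al_2+i\al_3)^6+(\text{a polynomial in }\al_1)+o(1),
\]
where $o(1)$ denotes an element of the even class that tends to zero as $i\to\infty$. The extension $\Phi$ is a bounded polynomial of degree at most six, even in $\al_3$, and
\begin{equation}\label{thin}
\pa_3^2\Phi=-a_3^2\big(a_1^{-2}\pa_1^2+a_2^{-2}\pa_2^2\big)\Phi .
\end{equation}
Hence $\pa_3\Phi=O(a_3^2)$, and this class contributes nothing to $\om_3$. Moreover, $\Phi$ converges to the polynomial in $(\al_1,\al_2)$ that agrees with $\lim\psi$ on $\pa B$. On the sphere,
\[
\re(\al_2+i\al_3)^6=32\al_2^6-48\al_2^4r^2+18\al_2^2r^4-r^6 .
\]
The $\al_2$-derivative of the right side is $6\al_2G_0$. A suitable multiple of $\re z^6$ therefore gives $\om_2=\pa_2(\al_2G)$, where $G$ is a polynomial in $\al_1^2,\al_2^2$ and $G\to G_0$ as $i\to\infty$.

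In the odd class, $\psi/a_3=e^{2u}\psi/a_2$ converges as $t\to\infty$. In particular $\Phi\to0$, so this class contributes nothing to $\om_2$. By \eqref{thin}, $\Phi/a_3$ converges to $\al_3$ times a polynomial in $(\al_1,\al_2)$, and this limit is determined by its boundary values. On the sphere, the mode $k=1$ is $\al_3$ times a polynomial in $\al_1$, which is annihilated by $\pa_2$. The mode $k=3$ has a nonzero coefficient by \eqref{phase}, and
\[
\im(\al_2+i\al_3)^3=\al_3(4\al_2^2-r^2)\quad\text{on }\pa B .
\]
So a suitable multiple of $\im z^3$ gives $\om_3=\al_2$.

Let $\phi_1$ be the sum of these two multiples. For $i$ large, we have $|\kappa|<\delta$ and $\|G-G_0\|_{C^2}<\delta$. This proves the theorem.\qed

\end{document}
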